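\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\E}{\mathrm E}
\newcommand{\FK}{\mathrm{FK}}
\newcommand{\Kir}{\mathcal{K}ir}
\newcommand{\bK}{\mathbf K}
\newcommand{\Cx}{\mathsf C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Der}{\mathfrak D}
\newcommand{\Ecat}{\mathfrak E}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Rt}{R_{\mathrm{top}}}
\newcommand{\Ra}{R_{\mathrm{alg}}}
\numberwithin{equation}{section}
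\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\title[Continuous fields with arbitrary K-theory]{One-parameter continuous fields of Kirchberg algebras with arbitrary K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L35, 46L80, 19K35, 55P43}
\keywords{Kirchberg algebras, continuous fields, K-theory, sheaves}

\begin{document}

\begin{abstract}
We classify the separable continuous fields of stable UCT Kirchberg algebras over the unit interval, and over every compact metrizable space of dimension one, with no restriction on their K-theory. The invariant is a $\Z/2$-graded complex of sheaves of Abelian groups whose hypercohomology is filtrated K-theory, and every countable complex occurs. In dimension $d$ the same holds once the primes $p$ with $2p-3<d$ are inverted.
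\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classification of continuous fields of Kirchberg algebras by algebraic invariants. For a compact metrizable space $X$, let $\Kir(X)$ be the class of separable continuous $C(X)$-algebras whose fibers are stable Kirchberg algebras satisfying the UCT. The filtrated K-theory $\FK(A)$ of such a field consists of the groups $\K_*\bigl(A(Z\setminus Z')\bigr)$ for closed sets $Z'\subseteq Z\subseteq X$, with the maps induced by inclusions of pairs and the boundary maps.

A $\Z/2$-graded complex $C=(C^0\rightleftarrows C^1)$ of sheaves of Abelian groups on $X$ gives rise to a system of the same shape, its relative hypercohomology $\HH^*(Z,Z';C)$. We call $C$ \emph{countable} if these groups are countable. Let $\Der(X)$ be the derived category of $\Z/2$-graded complexes, obtained by inverting the quasi-isomorphisms.

Bentmann and Dadarlat \cite{BD} proved that filtrated K-theory classifies the fields in $\Kir([0,1])$ whose fibers have rational K-theory. It does not classify all fields \cite[Example~6.5]{DM}. We remove the hypothesis on the fibers by passing from hypercohomology groups to complexes.

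\begin{theorem}\label{thm:main}
Let $X$ be a compact metrizable space of covering dimension at most one, for instance $[0,1]$. One can assign to each $A\in\Kir(X)$ a countable complex $\Cx(A)\in\Der(X)$ and an isomorphism of $\FK(A)$ with the hypercohomology of $\Cx(A)$ such that the following hold.
\begin{enumerate}
\item An isomorphism $\FK(A)\cong\FK(B)$ lifts to a $C(X)$-linear $^*$-isomorphism if and only if it lifts to an isomorphism $\Cx(A)\cong\Cx(B)$ in $\Der(X)$. In particular, $A\cong B$ if and only if $\Cx(A)\cong\Cx(B)$.
\item Every countable complex is isomorphic to some $\Cx(A)$.
\end{enumerate}
\end{theorem}

There is also a unital version (Corollary~\ref{cor:unital}). If the fibers have trivial $\K_1$, the invariant reduces to the $\K_0$-sheaf $M$ and an arbitrary class in $\Ext^3(M,M)$ (Corollary~\ref{cor:even}). This class can be non-zero over the interval. Theorem~\ref{thm:main} is a case of Theorem~\ref{thm:general}, which treats spaces of any finite dimension $d$, provided that the primes $p$ with $2p-3<d$ act invertibly on the K-theory of the fibers.

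The proof has three ingredients:
\begin{itemize}
\item Kirchberg's classification \cite{Ki} and results of Dadarlat and Meyer \cite{D,DM}, which allow us to replace fields by sheaves of modules over the K-theory spectrum $\KU$;
\item the approximation of $X$ by finite posets of the same dimension, which extends the use of accordion spaces in \cite{BD};
\item a comparison of perfect $\KU$-modules with $\Z/2$-graded complexes that respects homotopies between morphisms (Theorem~\ref{thm:model}).
\end{itemize}

The third ingredient is the main new point. The homotopy category of $\KU$-modules is known to be equivalent to that of $\Z/2$-graded complexes. The general theorem of Patchkoria and Pstr\k{a}gowski on Franke's conjecture gives exactly this much for $\KU$ \cite[Theorem~8.2]{PP}, and Patchkoria obtained a triangulated equivalence at odd primes \cite{P}. A one-dimensional base requires an equivalence of homotopy $2$-categories at all primes, including $2$. We construct one for perfect modules.

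The first ingredient is not new in spirit. Bentmann \cite{B2} embedded the bootstrap category over a finite space into diagrams of $\KU$-modules, and Bunke \cite{Bu2} identified E-theory over a locally compact Hausdorff space with a category of E-valued sheaves. These descriptions are homotopy-theoretic rather than algebraic. Since \cite{Bu2} does not compare its groups with the classical ones that Kirchberg's theorem requires, we prove the case that we use.

Besides \cite{BD}, earlier algebraic classifications cover zero-dimensional spaces \cite{DM}; fields over $[0,1]$ whose fibers have one K-group zero and the other torsion-free \cite{DE} (see also \cite{DV}); and rational fields with vanishing boundary maps over finite-dimensional spaces \cite{B1}. Obstruction classes in $\Ext^2$ were used for classification by Bentmann and Meyer \cite{BM}. In the final section we show that Theorem~\ref{thm:main} fails in dimension four and say which cases remain open.

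\section{Preliminaries}

Throughout, $X$ is compact and metrizable, and $\dim X\le d<\infty$. We use $\infty$-categories as in \cite{HTT,HA}. We write $h\mathcal C$ for the homotopy category of $\mathcal C$, and $\map$ for mapping spectra. A \emph{localizing} subcategory is a triangulated subcategory closed under countable coproducts.

\subsection{Continuous fields of Kirchberg algebras}

For a $C(X)$-algebra $A$, an open set $U$ and closed sets $Z'\subseteq Z$, put $A(U)=C_0(U)A$, $A(Z)=A/A(X\setminus Z)$ and $A(Z\setminus Z')=\ker\bigl(A(Z)\to A(Z')\bigr)$.

Let $\Ecat(X)$ be the E-theory category of separable $C(X)$-algebras \cite[\S2]{DM}. It is the target of the universal half-exact, stable, homotopy invariant functor. It is triangulated by mapping cones, and every extension yields an exact triangle. Countable direct sums are coproducts in $\Ecat(X)$, and inductive limits of sequences are homotopy colimits.

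Let $\mathcal N$ be the class of separable nuclear continuous $C(X)$-algebras with UCT fibers. The members of $\Kir(X)$ are stable and belong to $\mathcal N$; see \cite[\S2.3]{BD}.

\begin{proposition}\label{pro:known}
Let $A,B\in\mathcal N$.
\begin{enumerate}
\item $\KK(X;A,B)\cong\E(X;A,B)$ \cite[Theorem~5.4]{DM}. An element of this group is invertible if it induces bijections $\K_*(A(U))\to\K_*(B(U))$ for all open $U$ \cite[Theorem~4.6]{DM}, \cite[Theorem~1.4]{D}.
\item $A$ is $\KK(X)$-equivalent to a unital member of $\mathcal N$ with Kirchberg fibers \cite[Theorem~2.5]{D}.
\item If $A,B\in\Kir(X)$, every element of $\KK(X;A,B)$ is induced by a $C(X)$-linear $^*$-homomorphism. An invertible element is induced by an isomorphism \cite{Ki}; see also \cite{G} and \cite[\S2]{D}.
\item If $A$ and $B$ are unital with Kirchberg fibers, then they absorb $\mathcal O_\infty$. They are isomorphic if some $\KK(X)$-equivalence maps $[1_A]$ to $[1_B]$ \cite[Theorem~2.7 and its proof]{D}.
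\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:localizing}
The objects of $\Ecat(X)$ that are isomorphic to members of $\Kir(X)$ form a localizing subcategory containing $C_0(U)$ for every open $U$.
\end{corollary}

\begin{proof}
By (2) and stabilization, these are the objects isomorphic to members of $\mathcal N$. The class $\mathcal N$ contains $C_0(U)$ and is closed under suspensions and countable sums. By (3), it remains to treat the mapping cone of a $C(X)$-linear $^*$-homomorphism $\varphi\colon A\to B$. The cone is nuclear, and its fibers are the cones of the maps $\varphi_x$. It is continuous because it is a $C(X)$-subalgebra of $A\oplus C_0((0,1],B)$. So it lies in $\mathcal N$.
\end{proof}

\subsection{Sheaves of module spectra}

Let $R$ be a commutative ring spectrum. By \cite[Theorem~7.3.4.9]{HTT}, the $\infty$-category $\Shv(X;R)$ of sheaves of $R$-modules can be described as that of contravariant functors $F$ from closed subsets of $X$ to $\Mod(R)$ with the following properties:
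\begin{itemize}
\item[(S1)] $F(\emptyset)=0$;
\item[(S2)] $F(Z\cup Z')\simeq F(Z)\times_{F(Z\cap Z')}F(Z')$;
\item[(S3)] $F(Z)\simeq\colim F(Z')$, where $Z'$ runs through the closed neighborhoods of $Z$.
\end{itemize}
For $Z'\subseteq Z$, let $F(Z,Z')$ be the fiber of $F(Z)\to F(Z')$. We call $F$ \emph{countable} if all groups $\pi_*F(Z)$ are countable. As $X$ has finite dimension, equivalences are detected on the stalks $F(\{x\})$ \cite[\S\S7.2.1, 7.2.3]{HTT}.

For a subring $\Bbbk\subseteq\Q$, consider the differential graded ring $\Bbbk[u^{\pm1}]$ with $|u|=2$ and zero differential. Its modules are the $\Z/2$-graded complexes of $\Bbbk$-modules. The standard comparison of sheaves of complexes with complexes of sheaves \cite[\S2.1.2]{SAG} identifies $h\Shv(X;\Bbbk[u^{\pm1}])$ with the derived category $\Der(X;\Bbbk)$ of $\Z/2$-graded complexes of sheaves of $\Bbbk$-modules. Under this identification, $\pi_{-i}F(Z,Z')=\HH^i(Z,Z';F)$.

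\subsection{The K-theory sheaf}

K-theory lifts to a functor $\K$ from separable $C^*$-algebras to $\Mod(\KU)$. This functor is stable and homotopy invariant, takes extensions to cofiber sequences and preserves inductive limits; see \cite{Bu1}. Hence
\[
\bK(A)(Z)=\K\bigl(A(Z)\bigr)
\]
defines a countable sheaf, and $\pi_*\bK(A)(Z,Z')=\K_*\bigl(A(Z\setminus Z')\bigr)$. By the universal property of $\Ecat(X)$, we get a triangulated functor $\bK\colon\Ecat(X)\to h\Shv(X;\KU)$ that preserves countable coproducts. The sheaf $\bK(C(X))$ is the constant sheaf $\KU$, as one sees on stalks. Its restriction to $U$, extended by zero, is $\bK(C_0(U))$.

\begin{proposition}\label{pro:sheaves}
The functor $\bK$ is an equivalence from the category with objects $\Kir(X)$ and morphisms $\KK(X;A,B)$ to the homotopy category of countable sheaves of $\KU$-modules.
\end{proposition}

\begin{proof}
Let $H(A,B)$ denote either of the graded groups $\E_*(X;A,B)$ and $[\bK A,\bK B]_*$. Call $(A,B)$ \emph{good} if $\bK$ maps the first bijectively onto the second. The pair $(C(X),B)$ is good, since both groups are $\K_*(B)$. Both groups vanish if $A$ and $B$ are supported on disjoint closed sets. For E-theory this holds because the asymptotic morphisms involved are asymptotically $C(X)$-linear \cite[\S2.2]{DM}.

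We show that $(C_0(U),B)$ is good. Write $U=\bigcup V_n$ with $V_n$ open, and with closed neighborhoods $Z_n$ of $\overline{V_n}$ such that $Z_n\subseteq V_{n+1}$. By excision and the vanishing just noted,
\[
H\bigl(C_0(V_{n+1}),B(Z_n)\bigr)\cong H\bigl(C(X),B(Z_n)\bigr),\qquad
H\bigl(C_0(V_n),B\bigr)\cong H\bigl(C_0(V_n),B(Z_n)\bigr).
\]
Thus $H(C_0(V_{n+1}),B)\to H(C_0(V_n),B)$ factors, compatibly in both theories, through the group of the good pair $(C_0(V_{n+1}),B(Z_n))$. So $\bK$ induces a pro-isomorphism of the two towers. The Milnor sequences now show that $(C_0(U),B)$ is good. It follows that $(A,B)$ is good whenever $A$ lies in the localizing subcategory $\mathfrak B$ generated by the algebras $C_0(U)$. In particular, the essential image of $\mathfrak B$ is localizing.

Let $F$ be a countable sheaf. We construct $0=F_0\to F_1\to\cdots\to F$ with each $F_n$ in this image. The fiber $G_n$ of $F_n\to F$ is countable. So there is a countable sum $S_n$ of shifts of sheaves $\bK(C_0(U))$ with a map $S_n\to G_n$ that is onto on the homotopy groups of all stalks. Let $F_{n+1}$ be the cofiber of $S_n\to F_n$. Then $G_n\to G_{n+1}$ vanishes on the homotopy groups of stalks, whence $\colim F_n\simeq F$. Thus $F\simeq\bK(A')$ with $A'\in\mathfrak B$. By Corollary~\ref{cor:localizing} we may take $A'\in\Kir(X)$.

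Finally, apply this to $F=\bK(A)$ for $A\in\Kir(X)$. The equivalence $\bK(A')\simeq\bK(A)$ lifts to $\E(X;A',A)$, and the lift is invertible by Proposition~\ref{pro:known}(1). Hence $A\in\mathfrak B$, and $\bK$ is fully faithful on $\Kir(X)$.
\end{proof}

\section{Finite approximations of the base space}\label{sec:finite}

\begin{lemma}
There is a dense sequence $(f_i)$ in $C(X,\R)$ such that no point of $X$ is a zero of more than $d$ of its terms.
\end{lemma}

\begin{proof}
Since $\dim X\le d$, the maps $X\to\R^{d+1}$ that omit $0$ form an open dense set \cite[Theorem~VI.1]{HuW}. So, for any $d+1$ indices, the sequences whose corresponding terms have no common zero form an open dense subset of $C(X,\R)^{\mathbb N}$. The same holds for the sequences that meet a given non-empty basic open subset of $C(X,\R)$. Now apply Baire's theorem.
\end{proof}

Fix such a sequence. Let $\mathcal L_n$ be the lattice of closed sets generated by $\emptyset$, $X$ and the sets $\{f_i\ge0\}$, $\{f_i\le0\}$ for $i\le n$. Put $\mathcal L=\bigcup\mathcal L_n$. By density, every closed set has a neighborhood basis in $\mathcal L$.

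Let $[x]_n$ be the smallest member of $\mathcal L_n$ containing $x$, and order $P_n=\{[x]_n\mid x\in X\}$ by inclusion. Then $\mathcal L_n$ is identified with the lattice of down-sets of $P_n$. If $[y]_n\subsetneq[x]_n$, then more of $f_1,\dots,f_n$ vanish at $y$ than at $x$. Hence \emph{the nerve of $P_n$ has dimension at most $d$}. Define $q_n\colon P_{n+1}\to P_n$ by $[x]_{n+1}\mapsto[x]_n$.

Let $R$ be a commutative ring spectrum with countable homotopy groups, and let $\Perf(R)$ be the $\infty$-category of compact $R$-modules. Let $\Shv(\mathcal L;R)$ consist of the functors $\mathcal L^\op\to\Mod(R)$ that satisfy (S1) and (S2). For an $\infty$-category $\mathcal C$, put
\[
\mathcal P(\mathcal C)=\colim_n\bigl(\Fun(P_n^\op,\mathcal C),q_n^*\bigr),\qquad \mathcal P_R=\mathcal P(\Perf(R)).
\]

\begin{lemma}\label{lem:ind}
We have $\Shv(\mathcal L;R)\simeq\Ind(\mathcal P_R)$. Restriction identifies $\Shv(X;R)$ with the full subcategory of those objects that satisfy \textup{(S3)} for sets in $\mathcal L$.
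\end{lemma}

\begin{proof}
A functor on $\mathcal L_n^\op$ satisfies (S1) and (S2) if and only if $F(Z)\simeq\lim_{p\in P_n,\,p\subseteq Z}F(p)$ for all $Z$. This follows by induction on $Z$, because a non-empty member of $\mathcal L_n\setminus P_n$ is a union of two smaller ones. Such functors therefore form the $\infty$-category $\Fun(P_n^\op,\Mod(R))=\Ind\Fun(P_n^\op,\Perf(R))$. Restriction from $\mathcal L_{n+1}$ to $\mathcal L_n$ becomes the right adjoint of $q_n^*$. The limit along these right adjoints is $\Ind(\mathcal P_R)$ \cite[\S5.5.7]{HTT}.

If $F\in\Shv(\mathcal L;R)$ satisfies (S3), its left Kan extension to all closed sets is $Z\mapsto\colim F(Z')$, taken over the neighborhoods $Z'\in\mathcal L$ of $Z$. This extension satisfies (S1) and (S3). It satisfies (S2) because unions and intersections of neighborhoods of two closed sets form neighborhood bases of their union and intersection. By (S3), it is inverse to restriction.
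\end{proof}

For $Z'\subseteq Z$ in $\mathcal L_n$, let $S_{Z,Z'}$ be the diagram of spectra on $P_n^\op$ that is constant, with value the sphere spectrum, on $\{p\mid p\subseteq Z,\ p\not\subseteq Z'\}$ and zero elsewhere. It is natural in the pair and compatible with $q_n^*$. Write $S_Z=S_{Z,\emptyset}$. We have cofiber sequences $S_{Z'}\to S_Z\to S_{Z,Z'}\xrightarrow{\partial}\Sigma S_{Z'}$, and
\begin{equation}\label{eq:corep}
\map(S_{Z,Z'}\otimes R,F)\simeq F(Z,Z').
\end{equation}
The objects $S_Z\otimes R$ generate $\mathcal P_R$ as a thick subcategory. Hence $h\mathcal P_R$ is equivalent to a countable category. Moreover, the groups $\pi_*F(Z)$, $Z\in\mathcal L$, are countable if and only if the functor $yF=[-,F]$ on $h\mathcal P_R$ has countable values. In that case we call $F$ countable. For sheaves on $X$ this agrees with the earlier definition, by (S3).

The next lemma is the easy countable case of Brown--Adams representability \cite{Ad}.

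\begin{lemma}\label{lem:adams}
The functors isomorphic to $yF$ for a countable $F\in\Ind(\mathcal P_R)$ are exactly the colimits of sequences of representable functors on $h\mathcal P_R$. For countable $F$, every natural transformation $yF\to yG$ is induced by a morphism $F\to G$.
\end{lemma}

\begin{proof}
A sequence in $h\mathcal P_R$ lifts to $\mathcal P_R$, and its colimit in $\Ind(\mathcal P_R)$ is countable. Conversely, let $F$ be countable. The comma category $h\mathcal P_R/F$ is filtered and essentially countable, so it has a cofinal sequence $(c_n)$. The resulting map $\colim c_n\to F$ induces an isomorphism under $y$ and is therefore an equivalence. By the Milnor sequence, $[F,G]$ maps onto $\varprojlim[c_n,G]=\Hom(yF,yG)$.
\end{proof}

\begin{lemma}\label{lem:lifting}
Let $\rho\colon\mathcal G\to\mathcal C$ be an essentially surjective functor. Suppose that, on mapping spaces and for all base points, it is bijective on $\pi_n$ for $n\le d$ and surjective on $\pi_{d+1}$. Then $h\mathcal P(\mathcal G)\to h\mathcal P(\mathcal C)$ is an equivalence.
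\end{lemma}

\begin{proof}
We may assume that $\rho$ is a categorical fibration. It is then surjective on objects. For $m\ge1$, a lifting problem for $\partial\Delta^m\subset\Delta^m$ amounts to one for $S^{m-2}\subset D^{m-1}$ in mapping spaces. So $\rho$ has the right lifting property for $\partial\Delta^m\subset\Delta^m$ whenever $m\le d+2$.

Let $P$ be the nerve of $P_n^\op$. We can lift along $P\times\partial\Delta^j\subset P\times\Delta^j$ for $j=0,1,2$, since $P\times\Delta^j$ has dimension at most $d+2$. This shows that $h\Fun(P,\mathcal G)\to h\Fun(P,\mathcal C)$ is essentially surjective, full and faithful. Now pass to the colimit over $n$.
\end{proof}

\section{An algebraic model for perfect modules}\label{sec:model}

Fix a subring $\Bbbk\subseteq\Q$ such that
\begin{equation}\label{eq:primes}
\text{every prime $p$ with $2p-3<d$ is invertible in $\Bbbk$.}
\end{equation}
For $d\le1$ we may take $\Bbbk=\Z$. Let $R$ be either of the rings $\Rt=\KU\otimes\Bbbk$ and $\Ra=\Bbbk[u^{\pm1}]$. In both cases $\pi_*R=\Bbbk[u^{\pm1}]$.

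\begin{theorem}\label{thm:model}
There are a stable $\infty$-category $\mathcal S$, a full subcategory $\mathcal G\subseteq\mathcal S$ containing $0$, and exact functors $\rho_R\colon\mathcal S\to\Mod(R)$ for $R=\Rt,\Ra$, with the following properties.
\begin{enumerate}
\item The essential image of $\mathcal G$ under $\rho_R$ is $\Perf(R)$.
\item For $x,x'\in\mathcal G$, the map $\pi_n\map(x,x')\to\pi_n\map(\rho_Rx,\rho_Rx')$ is surjective for all $n\ge0$ and bijective for $0\le n\le d$.
\item There are objects $g_0,g_1\in\mathcal G$ with $\rho_Rg_i=\Sigma^{-i}R$, and morphisms $v_0\colon\Sigma g_0\to g_1$ and $v_1\colon\Sigma g_1\to g_0$ that $\rho_R$ takes to multiplication by $u$ and to the identity, respectively.
\end{enumerate}
\end{theorem}

In particular, $\Perf(\KU)$ and $\Perf(\Z[u^{\pm1}])$ have equivalent homotopy $2$-categories. We first choose a common base ring for $\Rt$ and $\Ra$.

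\begin{lemma}
There is a connective commutative ring spectrum $T$ with maps to $\Rt$ and $\Ra$ such that $\pi_0T=\Bbbk$, and $\pi_nT=0$ if $n$ is odd or $0<n\le d$.
\end{lemma}

\begin{proof}
For $d\le1$, take $T=\mathrm{ku}\otimes\Bbbk$. In general, start with $\mathbb S\otimes\Bbbk$. By Serre's theorem, the $p$-torsion of $\pi_*\mathbb S$ begins in degree $2p-3$. So \eqref{eq:primes} gives $\pi_n(\mathbb S\otimes\Bbbk)=0$ for $0<n<d$, and also for $n=d>0$ if $d$ is even.

Kill $\pi_m$ for the odd $m\ge d$, in increasing order, by attaching $\mathbb E_\infty$-cells of dimension $m+1$. Each step leaves the lower homotopy groups unchanged. The map to $\Rt$ extends at each step because $\pi_m\Rt=0$. The map to $\Ra$ is the composite $T\to\pi_0T\to\Ra$.
\end{proof}

For $a\ge1$, let $T/a$ be the cofiber of $a\colon T\to T$, and put $T/0=T$. Define $R/a$ in the same way. Then $\pi_0(T/a)=\Bbbk/a$, and $\pi_n(T/a)=0$ for $n=1$ and for $0<n\le d$.

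Consider $W=\map_T(T/a,T/b)$ and $W_R=\map_R(R/a,R/b)$. If $a=0$, these are $T/b$ and $R/b$. Otherwise they are the fibers of multiplication by $a$ on $T/b$ and $R/b$. The long exact sequences give $\pi_0W=\Hom(\Bbbk/a,\Bbbk/b)$ and
\begin{equation}\label{eq:W}
\begin{aligned}
&\pi_jW\xrightarrow{\ \cong\ }\pi_jW_R&&\text{for $j=-1,0$},\\
&\pi_jW=0&&\text{for $j<-1$ and for $0<j<d$.}
\end{aligned}
\end{equation}
The group $\pi_dW$ need not vanish; for $T=\mathrm{ku}$ we have $\pi_1W=\Ext(\Z/a,\Z/b)$. The next lemma removes it. The device of treating a prime as a polynomial variable is borrowed from Hahn and Wilson \cite{HW}.

\begin{lemma}\label{lem:moore}
There are a stable $\infty$-category $\mathcal A$, objects $L_a\in\mathcal A$ for $a\ge0$, and an exact functor $f\colon\mathcal A\to\Mod(T)$ with $fL_a\simeq T/a$, such that $f$ is bijective on $\pi_0\map(L_a,L_b)$ and $\pi_n\map(L_a,L_b)=0$ for $0<n\le d$.
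\end{lemma}

\begin{proof}
Let $\Pi$ be the multiplicative monoid of positive integers. The commutative ring spectrum $T[\Pi]$ has even homotopy, namely a polynomial ring over $\pi_*T$ with one variable $t_p$ for each prime $p$. The elements $t_p-p$ form a regular sequence.

The quotient of an even commutative ring spectrum by a regular sequence is an associative algebra over that ring, by a theorem of Angeltveit \cite{An}; see also \cite[Theorem~1]{HW}. Let $T'$ be the $T[\Pi]$-algebra so obtained. The map $T\to T'$ is an equivalence of associative rings, and $a\in\Pi$ has image $a$ in $\pi_0T'=\Bbbk$. We identify $T'$-modules with $T$-modules. We work in symmetric spectra and take $T'$ cofibrant as a $T[\Pi]$-algebra, hence as a $T[\Pi]$-module \cite[Theorem~4.1]{SS}.

For $a\ge0$, let $M_a$ be the pointed $\Pi$-set obtained from $\{0,1,2,\dots\}$ by collapsing the multiples of $a$ to the base point. Then $M_0=\Pi_+$, and for $a\ge1$ the set $M_a$ is the cofiber of the injection $a\colon\Pi_+\to\Pi_+$. Therefore
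\[
T'\wedge_\Pi M_a\simeq T/a.
\]

Let $\mathcal M(a,b)$ be the pointed $\Pi$-set of pointed $\Pi$-maps $M_a\to M_b$. Such a map is determined by the image of $1$, which can be any element annihilated by $a$. Thus $\mathcal M(a,b)\cong M_e$, where $e=1$ if $b=0\ne a$ and $e=\gcd(a,b)$ otherwise. It is generated by the map $\varphi$ given by multiplication by $b/e$; here we read $0/0$ as $1$. Multiplication by the same number generates $\Hom(\Bbbk/a,\Bbbk/b)\cong\Bbbk/e$.

Composition in $\mathcal M$ is $\Pi$-bilinear, and $\Pi$ acts centrally on $T'$. Hence the spectra $T'\wedge_\Pi\mathcal M(a,b)$ are the morphism spectra of a spectral category, and $a\mapsto T'\wedge_\Pi M_a$ is a spectral functor from it to right $T'$-modules. Let $\mathcal A$ be the $\infty$-category of modules over this spectral category. Let $L_a$ be the representable modules, and let $f$ be the colimit-preserving extension of the functor.

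Then $\map(L_a,L_b)\simeq T'\wedge_\Pi M_e\simeq T/e$, which gives the vanishing statement. On $\pi_0$, the functor $f$ takes the generator $1\wedge\varphi$ of $\Bbbk/e$ to a generator of $\Hom(\Bbbk/a,\Bbbk/b)\cong\Bbbk/e$. So it is bijective there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We freely adjoin two arrows of degree one, which will become invertible over $R$.

Define an endofunctor of $\Mod(T)^2$ by $\Phi(N_0,N_1)=(\Sigma N_1,\Sigma N_0)$. Let $\mathcal Q$ be the presentable stable $\infty$-category of objects $N\in\Mod(T)^2$ equipped with a structure map $\Phi N\to N$. The forgetful functor has the left adjoint
\[
\Fr N=\bigoplus_{m\ge0}\Phi^mN.
\]
Consider two functors into $\mathcal Q$. The first equips $N\in\Mod(T)^2$ with the zero structure map. The second takes $M\in\Mod(R)$ to $(M,\Sigma M)$ with the structure map $(u,\mathrm{id})\colon(\Sigma^2M,\Sigma M)\to(M,\Sigma M)$, which is an equivalence. Both preserve limits and colimits, so they have left adjoints $\lambda_0\colon\mathcal Q\to\Mod(T)^2$ and $\lambda_R\colon\mathcal Q\to\Mod(R)$. Composing adjoints, we find
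\[
\lambda_0\Fr N\simeq N,\qquad \lambda_R\Fr N\simeq(R\otimes_TN_0)\oplus\Sigma^{-1}(R\otimes_TN_1).
\]
If $N$ is compact, then
\[
\map(\Fr N,\Fr N')\simeq\bigoplus_{m\ge0}\map(N,\Phi^mN').
\]
A left adjoint acts on this spectrum by composition with the unit of the adjunction at $\Fr N'$, and that unit respects the structure maps. Hence $\lambda_0$ is the projection to the summand $m=0$. On the $m$-th summand, $\lambda_R$ is extension of scalars followed by the $m$-fold structure map, that is, by a power of $u$.

Let
\[
\mathcal S=\mathcal A^2\times_{\Mod(T)^2}\mathcal Q
\]
be the fiber product along $f\times f$ and $\lambda_0$. Let $\rho_R$ be the projection to $\mathcal Q$ followed by $\lambda_R$. Let $\mathcal G$ be the full subcategory on the objects $(L,\Fr(fL))$, where both components of $L\in\mathcal A^2$ are finite sums of objects $L_a$.

Write $L_a^i$ for the object of $\mathcal G$ that has $L_a$ in component $i\in\{0,1\}$ and zero in the other. Then $\rho_RL_a^i=\Sigma^{-i}R/a$. A perfect $R$-module has finitely generated homotopy groups over the principal ideal domain $\Bbbk$, so it is a finite sum of such modules. This proves (1).

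Mapping spectra in a fiber product are fiber products. Hence, with $W$ and $W_R$ as in \eqref{eq:W},
\[
\map(L_a^i,L_b^j)\simeq\bigoplus_{\substack{m\ge0\\ m\equiv i-j\ (2)}}V_m,
\qquad V_0=\map(L_a,L_b),\quad V_m=\Sigma^mW\ \ (m\ge1).
\]
The functor $\rho_R$ maps $V_m$ to $\Sigma^mW_R$ by extension of scalars (after applying $f$ if $m=0$). It then identifies $\Sigma^mW_R$ with $\map(\rho_RL_a^i,\rho_RL_b^j)=\Sigma^{i-j}W_R$ by a power of $u$.

Fix $n\ge0$. Exactly one $m\in\{n,n+1\}$ has the parity of $i-j$. By \eqref{eq:W} and Lemma~\ref{lem:moore}, the group $\pi_nV_m$ maps bijectively onto $\pi_n\Sigma^{i-j}W_R$. This gives surjectivity.

Suppose now that $n\le d$, and let $V_{m'}$ be another summand. If $m'\ge1$, then $n-m'<-1$ or $0<n-m'<d$, so $\pi_nV_{m'}=0$ by \eqref{eq:W}. If $m'=0$, then $n>0$, so $\pi_nV_0=0$ by Lemma~\ref{lem:moore}. This proves (2).

For (3), take $g_i=L_0^i$, and let $v_0$ and $v_1$ be given by $1\in\pi_1V_1=\pi_0T$.
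\end{proof}

\section{Classification results}

Let $\Bbbk$ satisfy \eqref{eq:primes}. Let $\Kir(X;\Bbbk)$ be the class of $A\in\Kir(X)$ for which every $\K_*(A(x))$ is a $\Bbbk$-module.

\begin{theorem}\label{thm:general}
One can assign to each $A\in\Kir(X;\Bbbk)$ a countable complex $\Cx(A)\in\Der(X;\Bbbk)$ and isomorphisms
\begin{equation}\label{eq:FK}
\K_i\bigl(A(Z\setminus Z')\bigr)\cong\HH^i\bigl(Z,Z';\Cx(A)\bigr),
\end{equation}
natural in the closed pair and compatible with boundary maps, such that the following hold.
\begin{enumerate}
\item A homomorphism $\FK(A)\to\FK(B)$ is induced by an element of $\KK(X;A,B)$ if and only if it is induced by a morphism $\Cx(A)\to\Cx(B)$.
\item An isomorphism $\FK(A)\cong\FK(B)$ is induced by a $C(X)$-linear $^*$-isomorphism if and only if it is induced by an isomorphism $\Cx(A)\cong\Cx(B)$.
\item Every countable object of $\Der(X;\Bbbk)$ is isomorphic to some $\Cx(A)$.
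\end{enumerate}
\end{theorem}

\begin{proof}
A sheaf of $\KU$-modules is a sheaf of $\Rt$-modules precisely when the homotopy groups of its stalks are $\Bbbk$-modules. So Proposition~\ref{pro:sheaves} identifies $\Kir(X;\Bbbk)$, with $\KK(X)$-morphisms, with the countable objects of $h\Shv(X;\Rt)$.

Put $\mathfrak H=h\mathcal P(\mathcal G)$. By Theorem~\ref{thm:model} and Lemma~\ref{lem:lifting}, the functor $\rho_R\colon\mathfrak H\to h\mathcal P_R$ is an equivalence for both rings $R$. For $F\in\Shv(\mathcal L;R)$, define the functor $Y_RF=[\rho_R(-),F]$ on $\mathfrak H$. By Lemma~\ref{lem:adams}, $Y_R$ is full on countable objects. It maps them onto the colimits of sequences of representable functors on $\mathfrak H$, a class that does not depend on $R$.

The diagrams $S_{Z,Z'}\otimes g_i$ take values in $\mathcal G$, so they are objects of $\mathfrak H$. By \eqref{eq:corep},
\begin{equation}\label{eq:values}
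Y_RF(S_{Z,Z'}\otimes g_i)=\pi_{-i}F(Z,Z'),\qquad i=0,1,
\end{equation}
naturally in the pair. By Theorem~\ref{thm:model}(3), the boundary maps are induced by the morphisms $\partial\otimes v_i\colon S_{Z,Z'}\otimes g_i\to S_{Z'}\otimes g_{1-i}$ of $\mathfrak H$.

Since $R$ is $2$-periodic, condition (S3) on $\mathcal L$ can be tested on the groups \eqref{eq:values}. It therefore depends only on $Y_RF$. By Lemma~\ref{lem:ind}, the countable sheaves in $\Shv(X;\Rt)$ and those in $\Shv(X;\Ra)$ give rise to the same functors on $\mathfrak H$, up to isomorphism.

For each $A$, choose a countable complex $\Cx(A)$ and an isomorphism
\[
Y_{\Rt}\bK(A)\cong Y_{\Ra}\Cx(A).
\]
By \eqref{eq:values}, this yields \eqref{eq:FK} for pairs in $\mathcal L$. Passing to colimits over neighborhoods yields \eqref{eq:FK} for all closed pairs.

Both $\KK(X;A,B)$ and $\Hom_{\Der(X;\Bbbk)}(\Cx(A),\Cx(B))$ map onto the group of natural transformations between the corresponding functors on $\mathfrak H$. Such a transformation determines the induced map of filtrated K-theory. This proves (1).

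A morphism that induces an isomorphism of filtrated K-theory is invertible, by Proposition~\ref{pro:known}(1) in one category and by looking at stalks in the other. Hence (2) follows from (1) and Proposition~\ref{pro:known}(3).

Finally, if $C$ is a countable complex, then $Y_{\Ra}C\cong Y_{\Rt}\bK(A)\cong Y_{\Ra}\Cx(A)$ for some $A$. This isomorphism lifts to a morphism $C\to\Cx(A)$, which is invertible by \eqref{eq:values}. This proves (3).
\end{proof}

\begin{example}[Proof of Theorem~\ref{thm:main}]
For $d=1$, condition \eqref{eq:primes} holds with $\Bbbk=\Z$. Then $\Kir(X;\Z)=\Kir(X)$, and Theorem~\ref{thm:general} contains Theorem~\ref{thm:main}.
\end{example}

\begin{example}
For $d\le3$ we may take $\Bbbk=\Z[1/2]$, and for $d\le5$ we may take $\Bbbk=\Z[1/6]$. The choice $\Bbbk=\Q$ is allowed in every dimension. In this last case Section~\ref{sec:model} is not needed, because $\KU\otimes\Q\simeq\Q[u^{\pm1}]$.
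\end{example}

\begin{corollary}\label{cor:unital}
Consider the unital separable continuous $C(X)$-algebras whose fibers are UCT Kirchberg algebras with $\Bbbk$-modules as K-groups. The assignment $A\mapsto(\Cx(A\otimes\mathbb K),[1_A])$ is a bijection from their isomorphism classes to those of pairs $(C,e)$ with $C\in\Der(X;\Bbbk)$ countable and $e\in\HH^0(X;C)$.
\end{corollary}

\begin{proof}
The map is well defined and injective by Theorem~\ref{thm:general} and Proposition~\ref{pro:known}(4). Given $(C,e)$, Proposition~\ref{pro:known}(2) provides a unital field $A$ with $\Cx(A\otimes\mathbb K)\cong C$. As $A$ absorbs $\mathcal O_\infty$, the class $e$ is represented by a full projection in $A$ \cite{Cu}. The corresponding corner realizes $(C,e)$.
\end{proof}

We now make the invariant explicit for fibers with trivial $\K_1$. For the rest of this section, $\dim X\le1$ and $\Ext$ is taken in sheaves of Abelian groups. For a locally closed set $Y$, let $\Z_Y$ be the constant sheaf on $Y$ extended by zero.

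\begin{lemma}\label{lem:dim}
Every sheaf $N$ on $X$ has injective dimension at most three.
\end{lemma}

\begin{proof}
For open $U$ we have $\Ext^j(\Z_U,N)=H^j(U;N)=0$ for $j\ge2$. Hence $\Ext^j(\Z_Y,N)=0$ for $j\ge3$ and $Y$ locally closed.

Let $I\subseteq\Z_U$ be a subsheaf, with stalks $m(x)\Z$ where $m(x)\ge0$. The sets $\{x\mid1\le m(x)\le k\}$ are open. They define an exhaustive increasing filtration $(I_k)$ of $I$ with quotients of the form $\Z_Y$. So $\Ext^3(I_k,N)=0$, and the tower $\Ext^2(I_k,N)$ has surjective transition maps. The Milnor sequence gives $\Ext^3(I,N)=0$, whence $\Ext^4(\Z_U/I,N)=0$. Baer's criterion completes the proof.
\end{proof}

Suppose that the fibers of $A$ have trivial $\K_1$. Then the odd cohomology sheaf of $\Cx(A)$ vanishes. Its even cohomology sheaf $M$ satisfies $H^i(Z;M)=\K_i(A(Z))$ for closed $Z$ and $i=0,1$, since $\dim X\le1$. We call $M$ the $\K_0$-sheaf of $A$. We regard sheaves as complexes concentrated in even degree, so it makes sense to call a sheaf countable.

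\begin{corollary}\label{cor:even}
Let $\dim X\le1$. Each $A\in\Kir(X)$ whose fibers have trivial $\K_1$ has an invariant $\delta(A)\in\Ext^3(M,M)$, where $M$ is its $\K_0$-sheaf. An isomorphism of $\K_0$-sheaves lifts to a $C(X)$-linear $^*$-isomorphism if and only if it preserves $\delta$. All pairs $(M,\delta)$ with $M$ countable occur.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to classify the complexes $C$ with $H^0C=M$ and $H^1C=0$. Such a complex is countable if and only if $M$ is. By Lemma~\ref{lem:dim}, the spectral sequence that computes morphisms in $\Der(X)$ from $\Ext$-groups of cohomology sheaves has at most four non-zero columns. It yields three facts.
\begin{itemize}
\item[(i)] $\Der(C,J)=\Hom(H^0C,J)$ for an injective sheaf $J$.
\item[(ii)] $\Der(N',N)=\Hom(N',N)\oplus\Ext^2(N',N)$ for sheaves $N',N$; composition is the Yoneda product.
\item[(iii)] If $H^1C'=0$, $H^0C'=N$ and $\Ext^3(N,N)=0$, then $\mathrm{id}_N$ lifts to an isomorphism $C'\cong N$.
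\end{itemize}

Choose an exact sequence $0\to M\to J\xrightarrow{\pi}N\to0$ with $J$ injective. Then $\Ext^3(N,N)=0$ and $\Ext^2(M,N)\cong\Ext^3(M,M)$. So we have an exact sequence
\begin{equation}\label{eq:ext}
\Ext^2(N,N)\xrightarrow{\pi^*}\Ext^2(J,N)\to\Ext^3(M,M)\to0.
\end{equation}
By (i)--(iii), the inclusion of $M$ extends to an exact triangle
\[
C\to J\xrightarrow{\pi+\varepsilon}N\to\Sigma C,\qquad\varepsilon\in\Ext^2(J,N).
\]
Let $\delta(C)$ be the image of $\varepsilon$ in $\Ext^3(M,M)$.

To check naturality, let $C\to\tilde C$ induce $a\colon M\to\tilde M$. Extend $a$ to $b\colon J\to\tilde J$, inducing $c\colon N\to\tilde N$. By (i), there is a map of triangles with components $b$ and $c+\eta$ for some $\eta\in\Ext^2(N,\tilde N)$. Then $c\varepsilon+\eta\pi=\tilde\varepsilon b$. Restricting to $M$ gives $a\,\delta(C)=\delta(\tilde C)\,a$. So $\delta$ is natural and independent of choices.

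Conversely, suppose that $M=\tilde M$ and $\delta(C)=\delta(\tilde C)$. Using the same $J$, we get $\tilde\varepsilon=\varepsilon+\eta\pi$ from \eqref{eq:ext}. The automorphisms $\mathrm{id}_J$ and $1+\eta$ then extend to an isomorphism $C\cong\tilde C$ that induces the identity on $M$. Finally, the fiber of $\pi+\varepsilon$ realizes any given $\varepsilon$, so every $\delta$ occurs by \eqref{eq:ext}.
\end{proof}

\begin{example}
Let $X=[0,1]$ and $U=\bigcup_{n\ge1}\bigl(\frac1{n+1},\frac1n\bigr)$. Then $H^1(X;\Z_U)=\bigoplus\Z$ and $H^1((0,1];\Z_U)=\prod\Z$. So $\Ext^2(\Z_{\{0\}},\Z_U)=\prod\Z/\bigoplus\Z$. For a prime $p$, it follows that
\[
\Ext^3\bigl((\Z/p)_{\{0\}},\Z_U\bigr)=\textstyle\prod\Z/p\Big/\bigoplus\Z/p\ne0.
\]
Hence $M=(\Z/p)_{\{0\}}\oplus\Z_U$ is the $\K_0$-sheaf of non-isomorphic fields, one with $\delta=0$ and one with $\delta\ne0$. Their fibers are the stabilizations of $\mathcal O_{p+1}$, $\mathcal O_\infty$ and $\mathcal O_2$. So the theorem of Dadarlat and Elliott \cite{DE} that the $\K_0$-sheaf is complete for torsion-free fibers fails if torsion is allowed in even one fiber.
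\end{example}

\section{A remark on higher dimensions}

Some condition like \eqref{eq:primes} is necessary. Suppose that the prime $p$ is not invertible in $\Bbbk$. Let $X$ be the $2p$-skeleton of the infinite lens space $B\Z/p$. Its reduced integral cohomology is $\Z/p$ in degrees $2,4,\dots,2p$ and zero otherwise.

Let $1+x\in\K^0(X)$ be the class of the canonical flat line bundle. The Atiyah--Hirzebruch spectral sequence collapses, so $x$ is a nilpotent element of $p$-power order and $x^p\ne0$. The relation $(1+x)^p=1$ shows that $px$ is a unit multiple of $x^p$. Thus $px\ne0$, and $\K^0(X)\otimes\Bbbk$ has an element of order $p^2$.

Let $A=C(X)\otimes D$, where $D$ is the stable UCT Kirchberg algebra with $\K_0(D)=\Bbbk$ and $\K_1(D)=0$. Suppose that a complex $C$ admits isomorphisms \eqref{eq:FK} that are natural in the closed set. The class $1\in\K_0(A)=\HH^0(X;C)$ defines a morphism from the constant sheaf $\Bbbk$ to $C$, and this morphism is invertible on stalks. Hence $\K^0(X)\otimes\Bbbk\cong\bigoplus_jH^{2j}(X;\Bbbk)$. This is impossible, as the torsion of the right-hand side is annihilated by $p$.

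Thus, if $p$ is the least prime that is not invertible in $\Bbbk$, the conclusion of Theorem~\ref{thm:general} holds in dimensions up to $2p-3$ and fails in dimension $2p$. We have not decided dimensions $2p-2$ and $2p-1$. In particular, Theorem~\ref{thm:main} fails for $\R P^4$ and remains open in dimensions two and three.

We also do not claim that $\Cx$ is a functor on $\KK(X)$-morphisms. It depends on the choices fixed in Sections~\ref{sec:finite} and~\ref{sec:model}, and the proof makes it functorial only modulo the morphisms that vanish on $\mathfrak H$. The functor $Y_{\Rt}\bK(A)$ is a filtrated K-theory with generalized coefficients, of the kind discussed in \cite[\S5]{BD}. Theorem~\ref{thm:model} identifies its category of operations with a category of diagrams of chain complexes. The wildness observed in \cite{BD} is not removed by this, but it becomes a problem in the homological algebra of sheaves.

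\end{document}
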